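\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\CPb}{\overline{\mathbb{C}P}{}^2}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Genus and double points in closed four-manifolds]{Genus and double points of surfaces in closed simply connected four-manifolds}
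\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the genus of a surface in a closed simply connected four-manifold cannot always be traded for double points. This answers a question of Kronheimer. The proof rests on a construction of connected symplectic surfaces of arbitrarily negative self-intersection in one fixed symplectic four-manifold. In particular, the symplectic analogue of the bounded negativity conjecture is false.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General context}

Let $X$ be a closed simply connected smooth four-manifold and let $\alpha\in H_2(X;\Z)$. Write $g(\alpha)$ for the least genus of an embedded surface representing $\alpha$, and $c(\alpha)$ for the least number of double points of an immersed sphere representing $\alpha$. A double point can be replaced by a handle, so $g(\alpha)\le c(\alpha)$. In $\CP^2$ equality always holds: a general rational curve of degree $d$ has $\frac12(d-1)(d-2)$ nodes, and this is the minimal genus by the theorem of Kronheimer and Mrowka \cite{KM}. Kronheimer \cite{Kro} asked whether the same is true in general.

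\begin{question}[Kronheimer]\label{q:main}
Suppose a closed simply connected four-manifold contains an embedded surface of genus $g$. Is this surface homologous to an immersed sphere with at most $g$ double points?
\end{question}

For surfaces in the four-ball with a fixed knot as boundary, the answer is negative. Examples appear in the work of Murakami and Yasuhara \cite{MY} and of Owens and Strle \cite{OwSt}. Daemi and Scaduto \cite{DS}, Juh\'asz and Zemke \cite{JZ}, and Feller and Park \cite{FP} showed that the gap between the two numbers can be arbitrarily large. Borodzik, Liu and Zemke \cite{BLZ} obstructed the exchange of a handle for a double point of a given sign for certain singular curves in $\CP^2$, whose singular points are kept fixed. All these obstructions come from the knot on the boundary or from the links of the singular points. In Question~\ref{q:main} only a homology class is prescribed, and to our knowledge the question has remained open.

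\subsection{Overview of the paper}

Handles are compared with double points in \cite[Subsections 6.3 and 6.5]{BLZ}. There a curve is subject to two inequalities, coming from the top and the bottom correction terms of the boundary of its neighborhood. A handle relaxes both inequalities. A double point does not, and which restriction survives depends on its sign. We look for a surface on which two such inequalities bite at the same time, so that a sphere has to pay for each of them separately.

Our invariants differ from those of \cite{BLZ}, and the complement of our surface has an indefinite intersection form. We bound the number of positive double points by the symplectic Thom theorem, and the number of negative ones by the signature of a double branched cover. Adding two signed bounds is also the mechanism behind the examples of \cite{FP,JZ} in the four-ball. Our main result is the following.

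\begin{theorem*}[see Theorem~\ref{thm:main}]
There is a closed simply connected symplectic four-manifold $X$ containing connected symplectic surfaces $\Sigma_k$, $k=4,8,12,\dots$, with the following property. Every immersed sphere homologous to $\Sigma_k$ has at least $g(\Sigma_k)$ positive double points and at least $\frac k2-151$ negative double points. In particular, $c(\alpha)-g(\alpha)$ is unbounded on $H_2(X;\Z)$.
\end{theorem*}

The two bounds are classical, and the difficulty lies in making them effective together. The first one is sharp for symplectic surfaces. The second one is vacuous unless $\alpha^2<-4b_2^-(X)$, and it requires $\alpha$ to be divisible. We therefore need symplectic surfaces that are very negative compared with the size of the ambient manifold.

\begin{theorem*}[see Theorem~\ref{thm:ambient}]
There is a closed simply connected symplectic four-manifold $(X,\omega)$ with $b_2^-(X)=151$ that contains, for every positive multiple $k$ of $4$, a connected embedded $\omega$-symplectic surface $\Sigma_k$ such that $\Sigma_k^2=-2k$ and $[\Sigma_k]$ is divisible by $2$.
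\end{theorem*}

The surfaces are first built as multisections in the product of a surface of genus $7$ and a surface of genus $2$. We take $k$ parallel copies of a diagonal. They have total normal Euler number $-2k$, and about $k^2$ negative double points. We then cancel all the double points against positive ones. This costs a bounded number of handles in the base, provided we add many more sheets. The tool for this step is the displacement trick of Burago, Ivanov and Polterovich \cite{BIP}; see also \cite{Kot}. The way the handles of the base are used to create intersections was suggested by the flux computations of Kotschick and Morita \cite{KoMo} for foliated surface bundles.

\subsection{Applications and perspectives}

The bounded negativity conjecture predicts that the self-intersection numbers of irreducible curves on a given complex projective surface are bounded below; see \cite{BNC}. The second theorem above shows that the corresponding statement for embedded symplectic surfaces fails, even if the symplectic form is fixed. It also fails for a K\"ahler form on a product of two curves (Corollary~\ref{cor:product}). We do not claim that our surfaces are holomorphic, and we draw no conclusion about complex curves.

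A section of a surface bundle over a base of genus $h\ge1$ satisfies $|S^2|\le 2h-2$, and this bound is optimal \cite{BKM}. Mitsumatsu and Vogt \cite{MV} asked about bounds for multisections, and Bowden \cite{Bow} answered an asymptotic version of their question using stable commutator length. Theorem~\ref{thm:multi} shows that there is no bound in terms of the genera of the base and the fiber, already for a trivial bundle.

The obstruction persists if double points are replaced by the more general singularities allowed in \cite{BLZ}; see Corollary~\ref{cor:singular}. If $X$ is allowed to vary, the gap can be made proportional to the genus; see Proposition~\ref{prop:linear}.

Our method leaves three natural cases undecided. It says nothing about primitive classes, or about algebraic curves in complex surfaces. It also does not decide whether the number of \emph{positive} double points alone can be forced to exceed the genus of a symplectic surface.

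\subsection{Organization}

Section~\ref{sec:review} recalls two genus bounds and converts them into bounds on double points of each sign. Section~\ref{sec:braids} relates multisections to braids and proves the commutator lemma. In Section~\ref{sec:blocks} we describe three building blocks and assemble them into the surfaces $\Sigma_k$. In Section~\ref{sec:ambient} we make the ambient manifold simply connected. The main results are proved in Section~\ref{sec:trading}.

\subsection{Immersed and singular surfaces}\label{sub:conventions}

All manifolds are smooth and oriented. An \emph{immersed surface} is an immersion of a closed connected surface whose only multiple points are transverse double points. Its genus is the genus of the source. Our convention for commutators is $[x,y]=xyx^{-1}y^{-1}$.

Following \cite[Subsection 1.5]{BLZ}, we also consider images of closed connected surfaces that are smoothly embedded away from finitely many points, near which they are cones over links. Such a \emph{singular curve} is of \emph{weakly algebraic type} if each link is algebraic or is the mirror of an algebraic link. We write $\delta_+$ for the sum of the $\delta$-invariants of the singular points of the first kind, and $\delta_-$ for the corresponding sum over the second kind.

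\section{Review of genus bounds}\label{sec:review}

\subsection{Removing double points}

We regard $H_2(X;\Z)$ as a summand of the second homology of any connected sum $X\#X'$. The following lemma is standard; compare \cite{FS}.

\begin{lemma}\label{lem:remove}
Suppose $\alpha\in H_2(X;\Z)$ is represented by an immersed surface of genus $h$ with $p$ positive and $n$ negative double points. Then $\alpha$ is represented by a connected embedded surface of genus $h+p$ in $X\#n\CPb$, and by one of genus $h+n$ in $X\#p\CP^2$.
\end{lemma}

\begin{proof}
Near a double point the surface consists of two disks bounded by a Hopf link. Replacing them by an annulus raises the genus by one and preserves the homology class.

Near a negative double point we may assume that the two disks are the coordinate axes of $\C^2$, one of them with the reversed orientation. Blowing up the origin separates them. They meet the exceptional sphere with opposite signs, so the new surface represents $\alpha$ in $X\#\CPb$, and its genus is unchanged. Reversing the orientation of $X$, we see that a positive double point can be removed in the same way in $X\#\CP^2$. Now use the annuli for the double points of one sign and the connected sums for the others.
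\end{proof}

\subsection{Two inequalities}

We need the following two results. The first will be applied to surfaces of negative self-intersection.

\begin{theorem}[Ozsv\'ath--Szab\'o, see {\cite[Theorem 1.1]{OS}}]\label{thm:thom}
A connected embedded symplectic surface in a closed symplectic four-manifold has minimal genus among the connected embedded surfaces in its homology class.
\end{theorem}

\begin{theorem}[Rokhlin, Hsiang--Szczarba, see \cite{Rok,HS}]\label{thm:rokhlin}
Let $X$ be a closed four-manifold with $H_1(X;\Z)=0$. If a connected embedded surface of genus $h$ represents a class $\alpha$ divisible by $2$, then
\[
b_2(X)+2h\ge\left|\sigma(X)-\tfrac12\alpha^2\right|.
\]
\end{theorem}

A handle helps with both of the inequalities below, whereas a double point helps with only one. They play the role that the top and bottom correction terms play in \cite{BLZ}.

\begin{proposition}\label{prop:signed}
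Let $X$ be a closed simply connected symplectic four-manifold, and let $\Sigma\subset X$ be a connected embedded symplectic surface whose class is divisible by $2$. If an immersed surface of genus $h$ with $p$ positive and $n$ negative double points is homologous to $\Sigma$, then
\begin{equation}\label{eq:signed}
h+p\ge g(\Sigma),\qquad h+n\ge-\tfrac14\Sigma^2-b_2^-(X).
\end{equation}
\end{proposition}

\begin{proof}
The manifold $X\#n\CPb$ is the symplectic blow-up of $X$ at $n$ points outside $\Sigma$, and $\Sigma$ remains symplectic in it. By Lemma~\ref{lem:remove}, $\Sigma$ is homologous there to an embedded surface of genus $h+p$. Theorem~\ref{thm:thom} gives the first inequality.

In $X'=X\#p\CP^2$ the class of $\Sigma$ is divisible by $2$ and is represented by an embedded surface of genus $h+n$. Theorem~\ref{thm:rokhlin} gives
\[
2(h+n)\ge\sigma(X')-b_2(X')-\tfrac12\Sigma^2=-2b_2^-(X')-\tfrac12\Sigma^2.
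\]
Since $b_2^-(X')=b_2^-(X)$, this is the second inequality.
\end{proof}

\section{Multisections and braids}\label{sec:braids}

\subsection{Multisections}

For a surface $F$, let $\Conf_m(F)$ be the manifold of $m$-element subsets of $F$.

\begin{definition}
Let $S$ be a compact surface and let $\varphi\colon S\to\Conf_m(F)$ be smooth. The \emph{multisection} defined by $\varphi$ is
\[
\Sigma_\varphi=\{(x,y)\in S\times F\colon y\in\varphi(x)\}.
\]
\end{definition}

This is an embedded surface. Its projection to $S$ is an $m$-sheeted covering, which we use to orient it. Locally over $S$ it is the union of the graphs of $m$ maps to $F$, called the \emph{sheets}.

\begin{lemma}\label{lem:square}
If $S$ and $F$ are closed and the projection $\Sigma_\varphi\to F$ has degree $e$, then $\Sigma_\varphi^2=e\,\chi(F)$.
\end{lemma}

\begin{proof}
The surface $\Sigma_\varphi$ is transverse to the fibers $\{x\}\times F$. Its oriented normal bundle is therefore the pullback of $TF$.
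\end{proof}

\subsection{Cables}\label{sub:cables}

Let $D\subset\C$ be the closed unit disk. The braid group $\Br_m=\pi_1(\Conf_m(\Int D))$ has the standard generators $\sigma_1,\dots,\sigma_{m-1}$, given by counterclockwise half-turns. For $r\le m$ we regard $\Br_r$ as the subgroup generated by $\sigma_1,\dots,\sigma_{r-1}$. Recall that the exponent sum identifies the abelianization of $\Br_r$ with $\Z$ when $r\ge2$.

Consider quadruples $(z_1,z_2,v_1,v_2)$, where $z_1\ne z_2$ are points of $\Int D$ and $v_1,v_2$ are unit vectors. The directions of $z_1-z_2$, $v_1$ and $v_2$ define a homotopy equivalence from the space of such quadruples to $(S^1)^3$. A loop of quadruples is thus classified by three winding numbers $(\ell,f_1,f_2)$.

Given such a loop and positive integers $m_1,m_2$, replace $z_i$ by the $m_i$ points
\[
z_i+\varepsilon\,\frac{j}{m_i}\,v_i,\qquad j=1,\dots,m_i.
\]
If $\varepsilon>0$ is small, in a way that does not depend on $m_1$ and $m_2$, we obtain a loop in $\Conf_{m_1+m_2}(\Int D)$. We call it the \emph{cable} of the original loop.

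Let $\Theta_{m_1}\in\Br_{m_1}$ be the full twist. Let $\Lambda_{m_1,m_2}\in\Br_{m_1+m_2}$ be the braid in which the first $m_1$ strands travel together once counterclockwise around the next $m_2$ strands, neither group being twisted. These two braids commute, and their exponent sums are
\begin{equation}\label{eq:exponents}
m_1(m_1-1)\ \text{ for }\Theta_{m_1},\qquad 2m_1m_2\ \text{ for }\Lambda_{m_1,m_2}.
\end{equation}
They are the cables of the loops with winding numbers $(0,1,0)$ and $(1,0,0)$. Hence the cable of a loop with winding numbers $(\ell,f_1,0)$ represents the conjugacy class of
\begin{equation}\label{eq:cable}
\Lambda_{m_1,m_2}^{\,\ell}\,\Theta_{m_1}^{\,f_1}.
\end{equation}
If the motion takes place in a smaller disk and we add stationary points outside that disk, we get the conjugacy class of the same element in the larger braid group.

\subsection{Commutators after adding strands}

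The next lemma is a case of a theorem of Burago, Ivanov and Polterovich \cite{BIP}. We include their short argument.

\begin{lemma}\label{lem:commutators}
Suppose $\beta\in\Br_r$ has exponent sum zero. For all sufficiently large $m$, the braid $\beta$ is a product of two commutators in $\Br_m$.
\end{lemma}

\begin{proof}
Write $\beta=\gamma_1\cdots\gamma_q$, where $\gamma_i=[x_i,y_i]$ and $x_i,y_i\in\Br_r$. Let $m\ge(q+1)r$ and put $t=(\sigma_1\cdots\sigma_{m-1})^r$. For $w\in\Br_r$ set $w^{(i)}=t^iwt^{-i}$. For $0\le i\le q$, the subgroup $t^i\Br_rt^{-i}$ is generated by $\sigma_{ir+1},\dots,\sigma_{ir+r-1}$. These $q+1$ subgroups commute with one another. Therefore
\[
\prod_{i=1}^q\gamma_i^{(i)}=[x,y],\qquad\text{where }x=\prod_{i=1}^qx_i^{(i)},\quad y=\prod_{i=1}^qy_i^{(i)}.
\]
Put $w_i=\gamma_{i+1}\cdots\gamma_q$, so that $w_0=\beta$, $w_q=1$ and $w_iw_{i-1}^{-1}=\gamma_i^{-1}$. For $w=\prod_{i=0}^{q-1}w_i^{(i)}$ we have $twt^{-1}=\prod_{i=1}^qw_{i-1}^{(i)}$, and hence
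\[
[w,t]=w\,(twt^{-1})^{-1}=\beta\prod_{i=1}^q\left(\gamma_i^{-1}\right)^{(i)}=\beta\,[x,y]^{-1}.
\]
Thus $\beta=[w,t][x,y]$.
\end{proof}

\section{Building blocks for negative multisections}\label{sec:blocks}

\subsection{The fiber}\label{sub:fiber}

Let $F$ be a closed surface of genus $2$. We identify $D$ with a disk in $F$, preserving orientation, and fix a metric on $F$ that is Euclidean on $D$. Choose simple closed curves $a_1,b_1,a_2,b_2$ in $F\setminus D$ that form a standard basis: $a_i$ meets $b_i$ transversally in one point, and there are no other intersections.

We need two more simple closed curves $a$ and $b$, disjoint from $a_2$. They meet $D$ in the real and the imaginary diameter, respectively, and meet each other only at $0$. To obtain them, isotope copies of $a_1$ and $b_1$ inside a one-holed torus that contains $D$ and misses $a_2$.

A \emph{block} is a compact surface $S$ with connected boundary, together with finitely many maps $s\colon S\to F$, called \emph{centers}. The centers have pairwise disjoint graphs and send $\partial S$ into $\Int D$. Each center is equipped with a unit section $v$ of $s^*TF$. After composing with a map that collapses a thin collar, we may and will assume that near $\partial S$ all these data are independent of the normal coordinate.

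Assign to each center $s$ a positive integer $m_s$, its \emph{weight}, and replace $s$ by the $m_s$ maps
\begin{equation}\label{eq:sheets}
x\longmapsto\exp_{s(x)}\Bigl(\varepsilon\,\frac{j}{m_s}\,v(x)\Bigr),\qquad j=1,\dots,m_s.
\end{equation}
For small $\varepsilon$, independent of the weights, these are the sheets of a multisection over $S$. Its restriction to $\partial S$ is a loop of configurations in $\Int D$, which we call the \emph{boundary braid}.

In the next two subsections, $k$ is a positive multiple of $4$, $r=\frac52k-2$, and $m>r$ is even. All weights will be positive and even, and in each block they will add up to $m$.

\subsection{The diagonal block}

Let $S_1=F\setminus\{z\in D\colon|z|<\frac12\}$, oriented as a subset of $F$. The first center is the inclusion $S_1\to F$, with any unit vector field on $S_1$. The second center is the constant map $0$, with a constant vector. We give them the weights $k$ and $m-k$.

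The boundary of $S_1$ is the circle $|z|=\frac12$ traversed clockwise, so $\ell=-1$. By the Poincar\'e--Hopf theorem, the vector field has winding number $\chi(F)=-2$ along the counterclockwise circle. Hence $f_1=2$, while $f_2=0$. By \eqref{eq:cable}, the boundary braid is conjugate to
\[
\beta_1=\Lambda_{k,m-k}^{-1}\,\Theta_k^2.
\]

\subsection{The torus blocks}

Parametrize $a$ and $b$ by $\R/\Z$, so that $a(0)=b(0)=0$. On the torus $\R^2/\Z^2$ consider the maps
\[
s_1(\theta,\psi)=a(\theta),\qquad s_2(\theta,\psi)=b(\psi),
\]
with the unit tangent vectors of $a$ and $b$. The two maps agree only at the origin, where $s_1-s_2$ is a local diffeomorphism to $\C$. Remove a small open disk around the origin, on whose closure $|s_1|,|s_2|<\frac14$. On the boundary of the resulting one-holed torus we have $f_1=f_2=0$ and $\ell=\pm1$, the sign depending on the orientation.

Let $S_2$ be this one-holed torus, oriented so that $\ell=1$. We give $s_1$ and $s_2$ the weights $k$ and $m-k$. The boundary braid is conjugate to
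\[
\beta_2=\Lambda_{k,m-k}.
\]

Let $S_3$ be a second copy, oriented so that $\ell=-1$. Here we add a third center, the constant map $z_0=\frac34e^{i\pi/4}\notin a\cup b$, with a constant vector. We give the three centers the weights $\frac k2$, $2k-2$ and $m-r$. The boundary braid is conjugate to
\[
\beta_3=\Lambda_{k/2,\,2k-2}^{-1}.
\]

The weights are chosen for the sake of the following observation.

\begin{lemma}\label{lem:product}
The braid $\beta=\beta_1\beta_2\beta_3$ lies in $\Br_r$, does not depend on $m$, and has exponent sum zero.
\end{lemma}

\begin{proof}
Since $\Theta_k$ commutes with $\Lambda_{k,m-k}$, we have $\beta=\Theta_k^2\Lambda_{k/2,\,2k-2}^{-1}$. This braid involves only the first $r$ strands. By \eqref{eq:exponents}, its exponent sum is $2k(k-1)-k(2k-2)=0$.
\end{proof}

\subsection{Closing up}\label{sub:closing}

Let $S_0$ be a surface of genus $3$ with three boundary components. Glue the blocks to it, respecting orientations, to obtain a closed surface
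\[
B=S_0\cup S_1\cup S_2\cup S_3
\]
of genus $3+2+1+1=7$. Fix a metric on $B$. Let $Z_\varepsilon\subset B\times F$ be the union of $S_0\times D$ and of the sets
\[
\{(x,y)\in S_j\times F\colon\dist(y,s(x))\le\varepsilon\},
\]
where $j=1,2,3$ and $s$ runs over the centers of $S_j$. None of these objects depends on $k$ or $m$.

\begin{theorem}\label{thm:multi}
For every sufficiently small $\varepsilon>0$ there is a constant $C$ with the following property. For every positive multiple $k$ of $4$ there is a multisection $\Sigma_k\subset B\times F$ such that:
\begin{itemize}
\item[(a)] $\Sigma_k$ is connected;
\item[(b)] $\Sigma_k^2=-2k$;
\item[(c)] every sheet $u$ of $\Sigma_k$ satisfies $\|du\|\le C$;
\item[(d)] $\Sigma_k\subset Z_\varepsilon$, and $[\Sigma_k]=0$ in $H_2(Z_\varepsilon;\Z/2)$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix $k$. By Lemmas~\ref{lem:commutators} and~\ref{lem:product}, we can choose an even $m>r$ such that $\beta=[w,t][x,y]$ in $\Br_m$. Over $S_1\cup S_2\cup S_3$ we use the multisections \eqref{eq:sheets} with this value of $m$.

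The fundamental group of $S_0$ has a presentation
\[
\langle p_1,q_1,p_2,q_2,p_3,q_3,d_1,d_2,d_3\mid[p_1,q_1][p_2,q_2][p_3,q_3]=d_1d_2d_3\rangle,
\]
where $d_j$ is freely homotopic to $\partial S_j$, oriented as the boundary of $S_j$. The assignment
\[
(p_1,q_1)\mapsto(w,t),\quad(p_2,q_2)\mapsto(x,y),\quad(p_3,q_3)\mapsto(\sigma_1\cdots\sigma_{m-1},1),\quad d_j\mapsto\beta_j
\]
defines a homomorphism $\pi_1(S_0)\to\Br_m$. Since $S_0$ is homotopy equivalent to a graph, this homomorphism is induced by a map $\varphi_0\colon S_0\to\Conf_m(\Int D)$. The restriction of $\varphi_0$ to $\partial S_j$ is freely homotopic to the boundary braid of $S_j$. After a homotopy, $\varphi_0$ is smooth, agrees with the three boundary braids, and is independent of the normal coordinate on a closed collar $A$ of $\partial S_0$. We use the same collar for all $k$.

We now rescale $\varphi_0$. Fix a smooth function $\rho\colon S_0\to[0,1]$, supported in $A$ and equal to $1$ near $\partial S_0$. For $0<\lambda<1$, multiply all the points of the configuration $\varphi_0(x)$ by the positive number $\lambda+(1-\lambda)\rho(x)$. The points stay distinct and stay in $\Int D$. The new map is homotopic to $\varphi_0$ and is unchanged near $\partial S_0$. Together with the three blocks it gives a smooth map $\varphi\colon B\to\Conf_m(F)$. We put $\Sigma_k=\Sigma_\varphi$, with $\lambda$ to be chosen in the proof of (c).

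(a) The monodromy of the covering $\Sigma_k\to B$ along $p_3$ is the permutation of $\sigma_1\cdots\sigma_{m-1}$. This is an $m$-cycle, so $\Sigma_k$ is connected.

(b) We compute the degree of $\Sigma_k\to F$ at a point of $F$ lying at distance greater than $\varepsilon$ from $D\cup a\cup b$. Such a point is reached only by the $k$ sheets over $S_1$ that surround the inclusion. Each of them is homotopic to the inclusion as a map $(S_1,\partial S_1)\to(F,D)$, so it has degree one. The total degree is $k$, and Lemma~\ref{lem:square} gives $\Sigma_k^2=-2k$.

(c) The sheets over the blocks belong to the compact families of maps $\exp_s(\varepsilon\tau v)$, $\tau\in[0,1]$. These families do not depend on $k$, so the derivatives of the sheets are uniformly bounded. In particular, the derivatives of the sheets of $\varphi_0$ over $A$ are bounded by a constant $C_0$ independent of $k$. The rescaled sheets over $A$ then have derivatives bounded by $C_0+\sup\|d\rho\|$. Outside $A$ the sheets of $\varphi_0$ are multiplied by the constant $\lambda$. We choose $\lambda$, depending on $k$, so small that their derivatives are at most $1$.

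(d) The inclusion holds by construction. Since $H_2(S_0\times D;\Z/2)=0$, the map
\[
H_2(Z_\varepsilon;\Z/2)\longrightarrow H_2(Z_\varepsilon,S_0\times D;\Z/2)
\]
is injective. Shrink each sheet \eqref{eq:sheets} to its center. This homotopy stays in $Z_\varepsilon$, and over the boundaries of the blocks it stays in $S_0\times D$. The image of $[\Sigma_k]$ in the relative group is therefore $\sum_sm_s[\operatorname{graph}(s)]$. It vanishes because all the weights are even.
\end{proof}

\begin{corollary}\label{cor:product}
There is a product K\"ahler form on $B\times F$ for which all the surfaces $\Sigma_k$ are symplectic.
\end{corollary}

\begin{proof}
Let $\omega_B$ and $\omega_F$ be the area forms of the two metrics, and put
\begin{equation}\label{eq:omega0}
\omega_0=(C^2+1)\,\omega_B+\omega_F.
\end{equation}
On the graph of a sheet $u$, this form restricts to $(C^2+1+\det du)\,\omega_B\ge\omega_B$.
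\end{proof}

\section{Topology of the ambient manifold}\label{sec:ambient}

We now kill the fundamental group of $B\times F$ by operations that take place away from all the surfaces $\Sigma_k$ at once.

\subsection{Fourteen tori}

Choose seven pairs $(x_i,y_i)$ of simple closed curves in $B$, as follows.
\begin{itemize}
\item For $i=1,2$, take $(x_i,y_i)=(a_i,b_i)$, regarded as curves in $S_1\subset F$.
\item For $i=3,4$, take the circles $\theta=\frac12$ and $\psi=\frac12$ in $S_2$ and in $S_3$, respectively.
\item For $i=5,6,7$, take standard pairs of curves on the three handles of $S_0$.
\end{itemize}
The curves $x_i$ and $y_i$ meet transversally in one point, and different pairs are disjoint. They form a standard basis of $B$. In particular, they generate $H_1(B;\Z)$ freely and generate $\pi_1(B)$ normally.

Let $a_1'$ and $a_2'$ be disjoint parallel copies of $a_1$ and $a_2$, taken very close to them. Define pairs of disjoint curves in $F\setminus D$ by
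\[
(c_i,c_i')=\begin{cases}(a_2,a_2')&\text{if }i=1,3,4,\\(a_1,a_1')&\text{if }i=2,\\(b_1,b_2)&\text{if }i=5,6,7.\end{cases}
\]

\begin{lemma}\label{lem:tori}
The fourteen tori $x_i\times c_i$ and $y_i\times c_i'$ have the following properties.
\begin{itemize}
\item[(a)] They are pairwise disjoint, have trivial normal bundles, and are linearly independent in $H_2(B\times F;\R)$.
\item[(b)] Their fundamental groups normally generate $\pi_1(B\times F)$.
\item[(c)] They are disjoint from $Z_\varepsilon$ if $\varepsilon$ is small.
\end{itemize}
\end{lemma}

\begin{proof}
Tori with different indices have disjoint projections to $B$, and the two tori with the same index have disjoint projections to $F$. Their normal bundles are trivial because they are products of curves. They are independent in $H_1(B;\R)\otimes H_1(F;\R)$, because the $x_i$ and $y_i$ form a basis and the $c_i$ and $c_i'$ are nonzero in homology. This proves (a).

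Each of $a_1,b_1,a_2,b_2$ occurs among the curves $c_i,c_i'$, and these four curves normally generate $\pi_1(F)$. This gives (b).

For (c), the tori with $i\ge5$ lie in $\Int S_0\times(F\setminus D)$. For $i=1,2$, the centers of $S_1$ map $x_i\cup y_i$ into $a_i\cup b_i\cup\{0\}$, which misses $c_i\cup c_i'$. For $i=3,4$, the centers take values in $a\cup b\cup\{z_0\}$, which misses $a_2\cup a_2'$. So the tori with $i\le4$ are disjoint from $S_0\times D$ and from the graphs of all centers. The claim follows by compactness.
\end{proof}

From now on $\varepsilon$ is fixed, small enough for Theorem~\ref{thm:multi} and Lemma~\ref{lem:tori}.

\subsection{The symplectic sum}

We use the following form of Gompf's theorem \cite[Theorem 1.4]{Gompf}. Suppose two closed symplectic four-manifolds contain symplectic tori of equal area with trivial normal bundles. Then their fiber sum along these tori has a symplectic form. It can be chosen to agree with the form on the first manifold outside any prescribed neighborhood of the torus.

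\begin{theorem}\label{thm:ambient}
There is a closed simply connected symplectic four-manifold $(X,\omega)$ with $b_2^+(X)=39$ and $b_2^-(X)=151$ that has the following property. For every positive multiple $k$ of $4$, it contains a connected embedded $\omega$-symplectic surface $\Sigma_k$ such that $\Sigma_k^2=-2k$ and $[\Sigma_k]$ is divisible by $2$ in $H_2(X;\Z)$.
\end{theorem}

\begin{proof}
The tori of Lemma~\ref{lem:tori} are Lagrangian for the form $\omega_0$ of \eqref{eq:omega0}. We make them symplectic as in \cite[Lemma 1.6]{Gompf}. Since they are homologically independent, there is a closed two-form $\eta$ with integral $1$ over each of them. Since they are disjoint, we can add an exact form to $\eta$ so that it restricts to an area form on each of them.

For small $\tau>0$ the form $\omega_\tau=\omega_0+\tau\eta$ is symplectic, and the tori are $\omega_\tau$-symplectic. By Theorem~\ref{thm:multi}(c), the restriction of $\eta$ to the graph of any sheet of any $\Sigma_k$ is bounded in absolute value by $C'\omega_B$, with $C'$ independent of $k$. The restriction of $\omega_0$ is at least $\omega_B$. Hence for one sufficiently small $\tau$ all the surfaces $\Sigma_k$ are $\omega_\tau$-symplectic.

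Let $E(1)$ be the rational elliptic surface, with a K\"ahler form scaled so that a smooth fiber has area $\tau$. Let $(X,\omega)$ be the symplectic sum of $B\times F$ with fourteen copies of $E(1)$, taken along the fourteen tori and along smooth fibers. We perform the sums in neighborhoods of the tori that miss $Z_\varepsilon$. Then $X$ contains a neighborhood of $Z_\varepsilon$ with the form $\omega_\tau$. In particular it contains all the $\Sigma_k$ as symplectic surfaces, and $\Sigma_k^2=-2k$.

The complement of a smooth fiber in $E(1)$ is simply connected. By the van Kampen theorem, $\pi_1(X)$ is the quotient of $\pi_1(B\times F)$ by the normal closure of the fundamental groups of the tori. It is trivial by Lemma~\ref{lem:tori}(b).

By Theorem~\ref{thm:multi}(d), the class of $\Sigma_k$ vanishes in $H_2(Z_\varepsilon;\Z/2)$, hence also in $H_2(X;\Z/2)=H_2(X;\Z)\otimes\Z/2$. So it is divisible by $2$.

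Finally, $\chi(B\times F)=24$ and $\sigma(B\times F)=0$. Each fiber sum adds $12$ to the Euler characteristic and $-8$ to the signature. Thus $\chi(X)=192$ and $\sigma(X)=-112$, which gives $b_2^+(X)=39$ and $b_2^-(X)=151$.
\end{proof}

\section{Trading genus for double points}\label{sec:trading}

\subsection{Immersed surfaces}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $X$ and $\Sigma_k$ be as in Theorem~\ref{thm:ambient}. If an immersed surface of genus $h$ with $p$ positive and $n$ negative double points is homologous to $\Sigma_k$, then
\[
h+p\ge g(\Sigma_k),\qquad h+n\ge\frac k2-151.
\]
In particular, for $\alpha_k=[\Sigma_k]$ we have
\[
c(\alpha_k)-g(\alpha_k)\ge\frac k2-151.
\]
For $k\ge304$, the surface $\Sigma_k$ gives a negative answer to Question~\ref{q:main}.
\end{theorem}

\begin{proof}
The first two inequalities are \eqref{eq:signed}, with $\Sigma^2=-2k$ and $b_2^-(X)=151$. For $h=0$ their sum is $p+n\ge g(\Sigma_k)+\frac k2-151$. It remains to note that $g(\alpha_k)=g(\Sigma_k)$, by Theorem~\ref{thm:thom}.
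\end{proof}

\begin{remark}
Suppose $j$ handles of $\Sigma_k$ are traded for at most $j$ double points, so that $h=g(\Sigma_k)-j$ and $p+n\le j$. The first inequality forces $p=j$ and $n=0$. The second one then says that at least $\frac k2-151$ handles remain. Thus the first inequality forbids trading any handle for a negative double point, and the second forbids trading the last handles for positive ones. In \cite[Subsection 6.5]{BLZ} the analogous obstructions for singular curves of genus one appear as two alternatives. Here both occur for the same smooth surface.
\end{remark}

\subsection{Singular curves}

More complicated singular points do not help. We use the terminology of Subsection~\ref{sub:conventions}.

\begin{corollary}\label{cor:singular}
If a singular curve of weakly algebraic type and of genus $h$ in $X$ is homologous to $\Sigma_k$, then
\[
h+\delta_+\ge g(\Sigma_k),\qquad h+\delta_-\ge\frac k2-151.
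\]
In particular, for $k\ge304$ the class $\alpha_k$ is not represented by a sphere whose singular points all have algebraic links, whatever their number and type.
\end{corollary}

\begin{proof}
A generic perturbation of the parametrization of a plane curve singularity has exactly $\delta$ nodes. Hence an algebraic link bounds immersed disks in the four-ball, one for each component, with $\delta$ double points in total, all of them positive. Its mirror bounds disks with $\delta$ negative double points. Replacing the cones by these disks gives a homologous immersed surface of genus $h$ with $p=\delta_+$ and $n=\delta_-$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Comparing the gap with the genus}

The surface $\Sigma_k$ has genus $6m+1$, and our choice of $m$ is much larger than $k$. So the gap in Theorem~\ref{thm:main} is small compared with the genus. Repeating the construction gives a gap that grows linearly, at the price of changing the ambient manifold.

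\begin{proposition}\label{prop:linear}
There are a constant $\kappa>0$, closed simply connected symplectic four-manifolds $X_N$, and classes $\alpha^{(N)}\in H_2(X_N;\Z)$, for $N\ge1$, such that $g(\alpha^{(N)})\to\infty$ and
\[
c(\alpha^{(N)})\ge(1+\kappa)\,g(\alpha^{(N)}).
\]
\end{proposition}

\begin{proof}
Fix $k=312$, and fix $m$ as in the proof of Theorem~\ref{thm:multi}. Take $N$ copies of each of the three blocks, and replace $S_0$ by a surface of genus $3N$ with $3N$ boundary components. The $N$-th power of the relation used in Subsection~\ref{sub:closing} expresses $(\beta_1\beta_2\beta_3)^N$ as a product of $3N$ commutators. As before, we obtain a connected multisection with $m$ sheets, now over a base of genus $7N$. It has self-intersection $-2kN$ and genus $g_N=m(7N-1)+1\le7mN$.

The proof of Theorem~\ref{thm:ambient} applies with $N$ copies of each of the fourteen tori. It yields a simply connected symplectic manifold $X_N$ in which the multisection is symplectic and represents a class $\alpha^{(N)}$ divisible by $2$. We have $\chi(X_N)=196N-4$ and $\sigma(X_N)=-112N$, so $b_2^-(X_N)=154N-3$. By Theorem~\ref{thm:thom} and Proposition~\ref{prop:signed}, $g(\alpha^{(N)})=g_N$ and
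\[
c(\alpha^{(N)})-g_N\ge\frac{kN}{2}-(154N-3)=2N+3\ge\frac{2}{7m}\,g_N.
\]
We may take $\kappa=\frac{2}{7m}$.
\end{proof}

\end{document}
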